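\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nd}{\noindent}
\newcommand{\proof}{\textbf{Proof. }}

\makeatletter
\renewcommand{\section}{\@startsection{section}{1}{0mm}{1.5\baselineskip}{0.5\baselineskip}{\large\bf\centering}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{5mm}{0.5\baselineskip}{-0.5em}{\bf}}
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{5mm}{0.5\baselineskip}{-0.5em}{\bf}}
\makeatother

\begin{document}

\begin{center}
{\Large \bf Existence of Landau-Ginzburg potentials\\ for semisimple quantum cohomology}
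\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\nd We prove that a semisimple Frobenius manifold comes from a tame holomorphic function on a complex manifold with a holomorphic volume form if and only if its Stokes matrix is integral. If the volume form may take values in a flat line bundle, no condition is needed. In particular, every smooth projective variety with convergent semisimple quantum cohomology has an analytic Landau-Ginzburg model of the second kind, and Dubrovin's conjecture implies that it has one of the first kind.
\end{abstract}

\section{Introduction}

A.~Givental proposed in \cite{Gi} that the quantum differential equation of a variety $X$ should be solved by oscillating integrals $\int e^{-F/\theta}\omega$, where $F$ is a family of functions on non-compact complex manifolds and $\omega$ is a family of holomorphic volume forms. Such data are called a Landau-Ginzburg (LG) model of $X$. In the language of Frobenius manifolds one asks that quantum cohomology be the Saito structure of $F$, see \cite{Ma}, \cite{BaMa}. If $F$ has isolated critical points, this forces quantum cohomology to be generically semisimple.

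LG models in this sense have been found one class of varieties at a time. A.~Douai and C.~Sabbah \cite{DoSa} developed the theory for tame functions and applied it to Laurent polynomials. V.~Gorbounov and M.~Smirnov \cite{GoSm} showed that the usual potential of an odd-dimensional quadric lacks a critical point, restored it by a partial compactification, and matched the initial conditions. Their last step needed control of the potential at infinity, which they left open. Quadrics were later treated by X.~Hu \cite{Hu}. For flag varieties the small and the formal big quantum $D$-modules were matched with Rietsch's mirror in \cite{Ch} and \cite{HLYZZ}. All these works start from a candidate potential.

Here we start from the Frobenius manifold and ask whether a potential exists. Without a condition at infinity the question is empty, because a disjoint union of Morse germs will do. With such a condition there is a known obstruction: the entries of the Stokes matrix are intersection numbers of vanishing cycles, hence integers (cf. S.~Cecotti and C.~Vafa \cite{CeVa}). We show that in the complex analytic category it is the only obstruction.

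The closest earlier general result is due to B.~Dubrovin \cite{Du1}, who obtains a one-dimensional superpotential for a semisimple Frobenius manifold by inverting a period; see also \cite{DNOPS}. In general that potential is defined only on a part of a Riemann surface. Its continuation may have infinitely many critical points. We borrow the idea of building the space from its periods, but we do so in dimension two, where the fibres are open Riemann surfaces. We first realize the Stokes matrix by a smooth Lefschetz fibration, using the classical plumbing construction. Next we put on it a closed form with the required periods. Finally we make this form non-degenerate by M.~Gromov's convex integration, after which it defines the complex structure. The last step is a relative of the theorem of R.~Gunning and R.~Narasimhan \cite{GuNa} on forms without zeros on open Riemann surfaces.

\smallskip

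The outcome is Theorem \ref{Thm}. A semisimple Frobenius manifold has integral Stokes matrix if and only if it comes from a tame function over the whole complex line, with exactly the right critical points, and a primitive form without zeros. The dimension $d\geq 2$ can be prescribed. The integrals over the thimbles converge, and they are the canonical solutions of the structure connection. An arbitrary Stokes matrix is obtained by allowing a rank one local system. Integrality is also equivalent to the existence of a cohomologically tame function on a smooth affine surface, some of whose critical points produce the given Frobenius manifold. The consequences for quantum cohomology are in Corollary \ref{Cor}.

\medskip

\textbf{Remark.} This does not settle the algebraic problem of \cite{GoSm} for general $X$. Our models with the right number of critical points are not claimed to be affine, or even Stein, and our affine models have additional critical points. For Frobenius manifolds in general one cannot have both (Section \ref{SubSec: Limits}). We also do not prove that the Stokes matrices of quantum cohomology are always integral, which is a part of Dubrovin's conjecture \cite{Du2}.

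\section{Background and notation}

\subsection{Frobenius manifolds.}

Let $(M,\circ,e,g,E)$ be a Frobenius manifold of dimension $n$ with Euler field, $Lie_E\,g=Dg$. Put
\[
\cU(v)=E\circ v,\qquad \cV(v)=\nabla_vE-\tfrac D2 v .
\]
The operator $\cU$ is symmetric and $\cV$ is skew-symmetric. We work near a semisimple point. There the eigenvalues $u_1,\dots,u_n$ of $\cU$ are coordinates, and the fields $\partial/\partial u_i$ are the idempotents. Let $\nu_i$ be a multiple of $\partial/\partial u_i$ with $g(\nu_i,\nu_i)=1$. Then
\begin{align}\label{Eq: norm}
g(\nu_i,e)^2=g(\partial/\partial u_i,\partial/\partial u_i)\neq 0 .
\end{align}
We choose the base point $u^0$ so that $\mathrm{Im}\,u^0_1>\dots>\mathrm{Im}\,u^0_n$. Up to numbering, such points are dense in the semisimple locus. From now on $M$ is the germ at $u^0$. It is represented by a polydisc $B$, which we shrink when necessary.

Flat sections of the structure connection are the solutions of
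\begin{align}\label{Eq: flat}
\nabla_v\,y=-\theta^{-1}\,v\circ y,\qquad \theta\partial_\theta\, y=(\theta^{-1}\cU+\cV)\,y .
\end{align}
By \cite[Lecture 4]{Du1} there are unique formal solutions
\[
\hat y_i=e^{-u_i/\theta}\sum_{k\geq0}r_{ik}(u)\,\theta^k,\qquad r_{i0}=\nu_i .
\]
Their Borel sums solve \eqref{Eq: flat}. The Borel sums in two opposite directions are related by a constant unitriangular matrix $S$, the \textit{Stokes matrix}.

\subsection{Periods.}

We recall the description of $S$ by the Laplace transform, which goes back to \cite{BJL}. Put
\[
I_i=\sum_{k\geq 0}r_{ik}\frac{(\lambda-u_i)^k}{k!},\qquad \varphi_i=g(I_i,e).
\]
The second equation in \eqref{Eq: flat} says that $(u_i-\cU)r_{i,k+1}=(\cV-k)r_{ik}$. Equivalently, $I_i$ solves the Fuchsian system
\begin{align}\label{Eq: Fuchs}
(\lambda-\cU)\,\partial_\lambda I=\cV I .
\end{align}
Hence $I_i$ converges. We continue it to the \textit{cut plane}, the complement of the rays $u_j+\bR_{\geq0}$. On the cut plane we take $0<\arg(\lambda-u_j)<2\pi$.

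\subsubsection{Lemma.}\label{Lem: periods}

{\it There is a constant skew-symmetric matrix $(c_{ij})$ such that
\begin{align}\label{Eq: log}
\varphi_j-\frac{c_{ij}}{2\pi\ii}\,\varphi_i\log(\lambda-u_i)
\end{align}
is holomorphic near $\lambda=u_i$. Moreover, $S_{ij}=-c_{ij}$ for $i<j$.}

\smallskip

\proof The residue of \eqref{Eq: Fuchs} at $u_i$ is $R(v)=g(\nu_i,\cV v)\nu_i$. It satisfies $R\nu_i=0$ and $R^2=0$. So the solutions near $u_i$ are $H(\lambda)\left(v+\log(\lambda-u_i)Rv\right)$, where $H$ is holomorphic and $H(u_i)=\mathrm{Id}$. Since $I_i=H\nu_i$, we get \eqref{Eq: log} with
\[
c_{ij}=2\pi\ii\lim_{\lambda\to u_i}g(I_i,\cV I_j).
\]
By \eqref{Eq: Fuchs} the function $g(I_i,\cV I_j)$ does not depend on $\lambda$. Hence $c_{ij}=-c_{ji}$.

The Borel sum of $\hat y_j$ for $\theta>0$ is
\[
y_j=\theta^{-1}\int_{u_j}^{u_j+\infty}e^{-\lambda/\theta}I_j\,d\lambda .
\]
The Borel sum in the opposite direction, continued to $\theta>0$ through the upper half-plane, is the integral over a path which starts at $u_j$ and passes to the left of and above all the $u_i$. Deform this path into the $j$-th ray and loops around the rays with $i<j$. The result is $y_j-\sum_{i<j}c_{ij}y_i$. Thus $S_{ij}=-c_{ij}$, and in particular $c_{ij}$ does not depend on $u$. $\blacksquare$

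\subsection{Landau-Ginzburg models.}

Let $\Delta\subset\bC$ be a simply connected domain which contains all the $u_i$ and stays connected when the rays are removed. A \textit{twisted LG model} of $M$ over $\Delta$, of dimension $d\geq2$, consists of the following data: a holomorphic submersion $p\colon Y\to B$ with $d$-dimensional fibres $Y_u$, a holomorphic function $F\colon Y\to\Delta$, a rank one local system $\cL$ on $Y$, and a holomorphic relative $d$-form $\omega$ with values in $\cL$. We write $\pi=(p,F)$ and impose three conditions.

\begin{itemize}
\item[(1)] The restriction $F_u$ of $F$ to $Y_u$ has exactly $n$ critical points. They are non-degenerate, with critical values $u_1,\dots,u_n$.

\item[(2)] (\textit{Tameness.}) There is a smooth function $\rho\geq0$ on $Y$ such that $(\pi,\rho)\colon Y\to B\times\Delta\times\bR$ is proper, and $\pi$ is proper on the \textit{Milnor set}, the set of points where $(\pi,\rho)$ is not a submersion.

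\item[(3)] (\textit{Primitivity.}) In a flat frame of $\cL$ near the $i$-th critical point, the stationary phase expansion of $\int e^{-F/\theta}\omega$ at this point is $\pm(2\pi\theta)^{d/2}g(\hat y_i,e)$.
\end{itemize}

\nd We drop the word ``twisted'' if $\cL=\bC$ and all the frames are equal to $1$. A model is \textit{global} if $\Delta=\bC$, and \textit{Calabi-Yau} if $\omega$ has no zeros.

Condition (2) is $M$-tameness in the sense of \cite{NeSa}, with an arbitrary exhaustion in place of the distance function. By Ehresmann's theorem for manifolds with boundary, it implies that $\pi$ is a locally trivial fibration away from the divisors $\lambda=u_i$, and that the Picard-Lefschetz formula holds.

Let $\delta_i$ be the $i$-th vanishing cycle, suitably oriented. Condition (3) is equivalent to
\begin{align}\label{Eq: GL}
\int_{\delta_i}\frac{\omega}{dF}=(2\pi)^{d/2}\sum_{k\geq0}g(r_{ik},e)\frac{(\lambda-u_i)^{d/2-1+k}}{\Gamma(d/2+k)} .
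\end{align}
For $d=2$ the right hand side is $2\pi\varphi_i$. In Lemma \ref{Lem: GM} we check that a model recovers the whole Frobenius structure.

\subsubsection{Theorem.}\label{Thm}

{\it Let $M$ be a germ of a semisimple Frobenius manifold as above.

\smallskip

(i) For every $d\geq2$, $M$ has a global Calabi-Yau twisted LG model of dimension $d$.

\smallskip

(ii) The following conditions are equivalent:
\begin{itemize}
\item[(a)] the Stokes matrix of $M$ is integral;
\item[(b)] $M$ has a global Calabi-Yau LG model of every dimension $d\geq2$;
\item[(c)] $M$ has a global LG model of some dimension;
\item[(d)] $M$ has an LG model over some $\Delta$ with $Y_{u^0}=f^{-1}(\Delta)$ and $F_{u^0}=f$, where $f$ is a cohomologically tame regular function on a smooth affine surface.
\end{itemize}
}

\nd The proof is completed in Section \ref{SubSec: Proof}.

\section{Construction of Landau-Ginzburg potentials}\label{Sec: Construction}

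\subsection{Positive forms.}

Put $du=du_1\wedge\dots\wedge du_n$ and $\Theta=du\wedge d\lambda$. Let $W\to B\times\bC$ be a smooth submersion whose fibres are oriented surfaces. We consider closed complex $(n+2)$-forms of the type
\[
\Omega=\Theta\wedge\alpha .
\]
The restriction of $\alpha$ to a fibre is closed and depends only on $\Omega$. Its periods will be called the periods of $\Omega$. One may multiply $\Omega$ by a holomorphic function of $(u,\lambda)$. One may also add $\Theta\wedge dh$ for any smooth function $h$, and this does not change the periods.

We call $\alpha$, or $\Omega$, \textit{positive} at a point if $\alpha$ maps the tangent plane of the fibre isomorphically onto $\bC$ and preserves the orientation. The same definitions apply to forms with values in a rank one local system.

\subsubsection{Lemma.}\label{Lem: convex}

{\it Let $s$ be a real function on $W$ whose differential along the fibres has no zeros on $H=\{s=0\}$, and let $Z\subset W$ be closed. Suppose that along $H$ there is a positive fibrewise $1$-form $\alpha_1$ which equals $\alpha$ at the points of $H\cap Z$. Then there is a smooth function $h$, vanishing near $Z$, such that $\alpha+dh$ is positive along $H$.}

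\smallskip

\proof See Appendix A. $\blacksquare$

\subsection{Critical points.}

Choose $\varepsilon>0$ so that the strips $V_i=\{|\mathrm{Im}(\lambda-u_i^0)|<4\varepsilon\}$ are disjoint, and assume that $|u_i-u_i^0|<\varepsilon$ on $B$. Put
\[
Z_i(r)=\{\mathrm{Re}(\lambda-u_i^0)\geq-r,\ |\mathrm{Im}(\lambda-u_i^0)|\leq r\},\qquad V_0=\bC-\bigcup_iZ_i(\varepsilon).
\]
All the $\varphi_j$ are holomorphic on $B\times V_0$. The function $\varphi_i$ and the functions \eqref{Eq: log} are holomorphic on $B\times V_i$.

Fix $i$ and consider the manifold $\{(u,x,y)\in B\times\bC^2 : u_i+xy\in V_i\}$ with the function $\lambda=u_i+xy$. Put
\[
\sigma=|x|^2-|y|^2,\qquad \Omega^{\mathrm{st}}=\frac{du\wedge dy\wedge dx}{2\pi\ii}=\Theta\wedge\frac{dx}{2\pi\ii\,x}=-\Theta\wedge\frac{dy}{2\pi\ii\,y}.
\]
At a point with $x=y=0$ we call a form positive if, near this point, it is holomorphic and has no zeros. The form $\varphi_i\Omega^{\mathrm{st}}$ has the right period on the vanishing cycle, but it vanishes where $\varphi_i$ does.

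\subsubsection{Lemma.}\label{Lem: local}

{\it There are a smooth function $h_i$, vanishing near $\{x=y=0\}$, and a smooth function $\delta\colon B\times V_i\to(0,1]$, such that $\varphi_i\Omega^{\mathrm{st}}+\Theta\wedge dh_i$ is positive on $P_i=\{|\sigma|<\delta\}$.}

\smallskip

\proof By \eqref{Eq: norm}, for small $r$ the function $\varphi_i$ has a logarithm on $\{|\lambda-u_i|\leq2r\}$. So there is a smooth function $\widetilde\varphi$ on $B\times V_i$, without zeros, which equals $\varphi_i$ for $|\lambda-u_i|\leq r$. Apply Lemma \ref{Lem: convex} on the complement of $\{x=y=0\}$, with $s=\sigma$, $Z=\{|\lambda-u_i|\leq r\}$ and $\alpha_1=\widetilde\varphi\,dx/(2\pi\ii x)$. The resulting form is positive along $\{\sigma=0\}$. Positivity is an open condition and $\{|\sigma|\leq1\}$ is proper over $B\times V_i$, so $\delta$ exists. $\blacksquare$

\subsection{The fibration.}

Take $n$ flat annuli $A_i=(-1,1)\times\bR/\ell\bZ$, with $\ell$ large. Let $(s_i,t_i)$ be the coordinates, $\vartheta_i=2\pi t_i/\ell$, and $\gamma_i=\{s_i=0\}$. Each annulus carries the trivial local system with a frame $e_i$.

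For every pair $i<j$ choose a non-empty finite list of signs $\epsilon_a$ and numbers $w_a\in\bC^*$ with
\begin{align}\label{Eq: plumbing}
\sum_a\epsilon_aw_a=\sum_a\epsilon_aw_a^{-1}=c_{ij}.
\end{align}
This is always possible: take two positive signs and the two roots of $w+w^{-1}=c_{ij}$. If $S$ is integral, we take all $w_a=1$ instead.

For each $a$ choose a square $(-1,1)^2$ in $A_i$ and one in $A_j$, so that different squares have disjoint closures. Identify the two squares by $(s_j,t_j)=\epsilon_a(t_i,-s_i)$, where $t_i$ and $t_j$ are measured from their centres. Identify the frames by $e_i=w_ae_j$. We obtain a connected oriented open surface $\Sigma$ with a flat metric and a local system $\cL$. It retracts onto the graph $\bigcup\gamma_i$.

The curves $\gamma_i$, with the frames dual to $e_i$, define classes in $H_1(\Sigma,\cL^\vee)$. These classes are linearly independent, because the curves have no common edges. For $\gamma\in H_1(\Sigma,\cL^\vee)$ let $m_i(\gamma)$ be its intersection number with $\gamma_i$, computed in the frame $e_i$. A crossing counts positively if $s_i$ decreases along it. Then \eqref{Eq: plumbing} says that
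\begin{align}\label{Eq: intersections}
m_i(\gamma_j)=c_{ij}\quad\text{for all } i,j .
\end{align}

We now glue a manifold $N$ over $B\times\bC$. Over $B\times V_0$ it is the product with $\Sigma$. Over $B\times V_i$ it is the union of $P_i$ and $B\times V_i\times(\Sigma-\{|s_i|\leq1/4\})$. These two pieces are glued along $1/4<|s_i|<1$ by
\[
s_i=\sigma/\delta,\qquad \vartheta_i=\arg x\ \text{ if }s_i>0,\qquad\vartheta_i=-\arg y\ \text{ if }s_i<0 .
\]
Over $B\times(V_0\cap V_i)$ we identify this union with the product, by extending the angular coordinate as
\[
\vartheta_i=\arg x-\kappa(s_i)\arg(\lambda-u_i).
\]
Here $\kappa$ is smooth, equal to $1$ for $s\leq-1/4$ and to $0$ for $s\geq1/4$.

The projection $\pi\colon N\to B\times\bC$ is a family of smooth Lefschetz fibrations with fibre $\Sigma$ and vanishing cycles $\gamma_i$. The local system $\cL$ extends to $N$, with the frame $e_i$ on $P_i$. We will use the closed subsets
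\[
T_i=\{\lambda\in Z_i(\varepsilon),\ |s_i|\leq1/4\},\qquad K_i=\{\lambda\in Z_i(2\varepsilon),\ |s_i|\leq1/2\}
\]
of $P_i$. The set $K_i$ is a contractible neighbourhood of $T_i$. The complement $N^\circ=N-\bigcup T_i$ is an open subset of $B\times\bC\times\Sigma$.

\subsection{A closed form.}

\subsubsection{Lemma.}\label{Lem: closed}

{\it There is a closed $\cL$-valued form $\Omega$ on $N$ which is of the type $\Theta\wedge\alpha$ away from the critical points, and which equals $(\varphi_i\Omega^{\mathrm{st}}+\Theta\wedge dh_i)\,e_i$ near $K_i$.}

\smallskip

\proof \textit{1. Extension of $\Omega^{\mathrm{st}}$.} We use the frame $e_i$ on $A_i$. Since $\gamma_i\neq0$ in homology, there is a closed $\cL$-valued $1$-form $\beta_i$ on $\Sigma$ equal to $d\vartheta_i/2\pi$ for $|s_i|\leq7/8$. Let $\chi(s_i)$ be a cut-off function, equal to $1$ for $|s_i|\leq3/4$ and supported in $|s_i|<7/8$.

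Over $B\times V_i$ define $\Omega_i$ as follows. It equals $\Omega^{\mathrm{st}}$ for $|s_i|\leq3/4$, and $\Theta\wedge\beta_i$ outside $P_i$. For $s_i\geq1/4$ and for $s_i\leq-1/4$ it equals, respectively,
\[
\Theta\wedge\Big(\beta_i+\frac{d(\chi\log|x|)}{2\pi\ii}\Big)\qquad\text{and}\qquad\Theta\wedge\Big(\beta_i-\frac{d(\chi\log|y|)}{2\pi\ii}\Big).
\]
These formulas agree on the overlaps.

Let us compute the periods of $\Omega_i$ over $V_0\cap V_i$. Consider a segment $\vartheta_i=\mathrm{const}$ on which $s_i$ increases. The integral of $dx/x$ over its part $|s_i|\leq1/4$ is
\[
\log|x|_{s_i=1/4}+\log|y|_{s_i=-1/4}-\log(\lambda-u_i).
\]
The two outer parts of the segment cancel the first two terms. Every class $\gamma$ has a representative which meets $\{|s_i|\leq7/8\}$ only in such segments. So the period of $\Omega_i$ on $\gamma$ is
\begin{align}\label{Eq: reference}
\Pi_i(\gamma)=\int_\gamma\beta_i+\frac{m_i(\gamma)}{2\pi\ii}\log(\lambda-u_i).
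\end{align}

\textit{2. The periods of $\Omega$.} We claim that there is a holomorphic map $\Pi\colon B\times V_0\to H^1(\Sigma,\cL)$ such that $\Pi(\gamma_j)=\varphi_j$ and each $\Pi-\varphi_i\Pi_i$ extends holomorphically to $B\times V_i$.

Complete the $\gamma_j$ to a basis of $H_1(\Sigma,\cL^\vee)$. On $\gamma_j$ the extension property holds by \eqref{Eq: log}, \eqref{Eq: intersections} and \eqref{Eq: reference}. For any other basis element $\gamma$, the functions $\varphi_i\Pi_i(\gamma)$ form a \v Cech $1$-cocycle for the cover $B\times V_0,\dots,B\times V_n$, which has no triple intersections. This cocycle is a coboundary, because $H^1(B\times\bC,\cO)=0$. This gives $\Pi(\gamma)$.

Let $\Omega_0'$ be the form over $B\times V_0$ obtained from $\Pi$ by a linear choice of closed representatives on $\Sigma$. The class $\Pi-\varphi_i\Pi_i$ vanishes on $\gamma_i$. So it has closed representatives $\beta_i'$ which depend holomorphically on $(u,\lambda)\in B\times V_i$ and vanish for $|s_i|\leq7/8$. Over $B\times V_i$ put
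\[
\Omega_i'=\varphi_i\Omega_i+\Theta\wedge\beta_i'+\Theta\wedge d(\chi h_i).
\]

\textit{3. Gluing.} Over $B\times(V_0\cap V_i)$ the form $\Omega_0'-\Omega_i'=\Theta\wedge\alpha$ has zero periods. Hence $\alpha=dk$ along the fibres, for a smooth section $k$ of $\cL$. Modulo the $du_j$ and $d\lambda$, the form $\alpha-dk$ is a combination of the $d\bar u_j$ and $d\bar\lambda$. Since $\Theta\wedge d\alpha=0$, its coefficients are flat along the fibres, and it is a $\bar\partial$-closed $(0,1)$-form on the base with values in $H^0(\Sigma,\cL)$. The base is Stein, so this form is $\bar\partial$-exact. Thus $\Omega_0'-\Omega_i'=\Theta\wedge dk_i$ for some $k_i$.

Let $\chi_i(\lambda)$ vanish near $Z_i(2\varepsilon)$ and equal $1$ outside $Z_i(3\varepsilon)$. Take $\Omega=\Omega_i'+\Theta\wedge d(\chi_ik_i)$ over $B\times V_i$, and $\Omega=\Omega_0'$ elsewhere. $\blacksquare$

\subsection{Positivity.}

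Let $K\subset N$ be the union of the $K_i$ and of the hypersurfaces $H_i=N^\circ\cap\{s_i=0\}$.

\subsubsection{Lemma.}\label{Lem: spine}

{\it After adding to $\Omega$ a form $\Theta\wedge dh$, with $h=0$ near $\bigcup K_i$, we may assume that $\Omega$ is positive along $K$.}

\smallskip

\proof The form $\Omega=\Theta\wedge\alpha$ is already positive near $\bigcup K_i$.

The manifold $N$ is homotopy equivalent to the graph $\bigcup\gamma_i$ with a disc attached along each $\gamma_i$. These curves have no common edges, so $N$ is homotopy equivalent to a graph. The $K_i$ are disjoint and contractible, so $H^2(N,\bigcup K_i;\bZ)=0$. Away from the critical points, positive fibrewise $1$-forms are the sections of a bundle with fibre $GL_2^+(\bR)\simeq S^1$. By obstruction theory there is a positive fibrewise form $\alpha_1$, not necessarily closed, which equals $\alpha$ near $\bigcup K_i$.

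Let $q\in\gamma_i\cap\gamma_j$ be the centre of a square. For each $(u,\lambda)$ take the linear function on this square with differential $(\alpha_1-\alpha)_{(u,\lambda,q)}$, and multiply it by a cut-off function on the square. The result vanishes for $(u,\lambda)$ near $B\times(Z_i(2\varepsilon)\cup Z_j(2\varepsilon))$, so it extends by zero to $N$. Adding its differential to $\alpha$, for all $q$, we achieve $\alpha=\alpha_1$ on all the intersections $H_i\cap H_j$.

Now apply Lemma \ref{Lem: convex} successively to $H_1,\dots,H_n$. At the $i$-th step take
\[
W=N^\circ\cap(B\times\bC\times A_i),\qquad Z=W\cap\Big(\bigcup_jK_j\cup\bigcup_{j\neq i}H_j\Big).
\]
The equality $\alpha=\alpha_1$ on $H_i\cap Z$ is not affected by the previous steps. Multiply the resulting function by a cut-off function of $s_i$ and extend it by zero. This makes $\alpha$ positive along $H_i$, and changes nothing near the $K_j$ or near the other hypersurfaces. $\blacksquare$

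\medskip

Choose a smooth even function $k(s)$ with $k(0)=0$, $k'>0$ on $(0,3/4)$, and $k=1$ on $[3/4,\infty)$. On $\Sigma$ put $\psi=\prod_ik(s_i)$, where the $i$-th factor is $1$ outside $A_i$. Then $\psi$ vanishes exactly on $\bigcup\gamma_i$. It has no critical values in $(0,1)$, and its sublevel sets below $1$ are compact.

Fix $c$ with $k(1/2)<c<1$. Let $N'$ be the union of the $T_i$ and $N^\circ\cap\{\psi\leq c\}$. This is a manifold with boundary, and it is proper over $B\times\bC$.

\subsubsection{Lemma.}\label{Lem: compress}

{\it There is an embedding $\Phi\colon N'\to N'$ over $B\times\bC$ such that $\Phi^*\Omega$ is positive everywhere. It is isotopic to the identity, and equal to the identity near $\bigcup T_i$.}

\smallskip

\proof Multiply the vertical field $-\mathrm{grad}\,\psi$ by a non-negative function which vanishes near $\bigcup T_i$ and equals $1$ outside $\bigcup K_i$. Its flow $\Phi_t$ is defined on $N'$ for all $t\geq0$. The functions $|s_i|$ do not increase along this flow, so a trajectory which enters $K_i$ stays there. A trajectory which has not entered $\bigcup K_i$ is a gradient trajectory of $\psi$.

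Let $Q\subset B\times\bC$ be compact. The points of $N'$ over $Q$ where $\Omega$ is not positive form a compact set disjoint from $K$. On this set $\psi\geq\eta$ for some $\eta>0$. The gradient flow carries $\{\psi\leq c\}$ into $\{\psi<\eta\}$ in finite time. So there is $t_Q$ such that, for all $t\geq t_Q$, the form $\Omega$ is positive on the part of $\Phi_t(N')$ over $Q$.

Take a locally finite cover of $B\times\bC$ by compact sets $Q$, and a smooth function $t(u,\lambda)$ which is at least $t_Q$ on each of them. Put $\Phi=\Phi_{t(u,\lambda)}$. $\blacksquare$

\subsection{The potential.}

\subsubsection{Lemma.}\label{Lem: surface}

{\it $M$ has a global Calabi-Yau twisted LG model of dimension $2$. If $S$ is integral, the model is untwisted.}

\smallskip

\proof Let $Y$ be the interior of $N'$. Replace $\Omega$ by $\Phi^*\Omega$, using the isotopy to identify $\Phi^*\cL$ with $\cL$.

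Away from the critical points write $\Omega=\Theta\wedge\alpha$ in a flat frame. By positivity, $du_1,\dots,du_n,d\lambda,\alpha$ span the $(1,0)$-forms of an almost complex structure. This structure is integrable because $\Theta\wedge d\alpha=0$. Near the $i$-th critical point $\Omega=\varphi_i\Omega^{\mathrm{st}}$, so there it is the structure given by the coordinates $(u,x,y)$. By the Newlander-Nirenberg theorem $Y$ is a complex manifold, and $\pi$ is holomorphic. The form $\Omega$ is closed and of type $(n+2,0)$, so it is holomorphic. It has no zeros.

Put $F=\lambda$ and define $\omega$ by $du\wedge\omega=2\pi\Omega$. Condition (1) is clear. The period of $\omega/dF$ on the $i$-th vanishing cycle is $2\pi\varphi_i$, which is (3).

For (2), let $\rho$ be a function of $\psi$ which vanishes for $\psi\leq k(1/2)$, has positive derivative afterwards, and tends to infinity as $\psi\to c$. Extend it by zero to the $T_i$. The Milnor set is $\{\rho=0\}$, and it is proper over $B\times\bC$.

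If $S$ is integral, then all $w_a=1$, and the $e_i$ glue to a global flat frame of $\cL$. $\blacksquare$

\subsubsection{Lemma.}\label{Lem: stab}

{\it If $(Y,F,\omega)$ is a global twisted LG model of dimension $d$, then $(Y\times\bC,\ F+z^2/2,\ \omega\wedge dz)$ is a global twisted LG model of dimension $d+1$.}

\smallskip

\proof Only (2) needs an argument. Replace $B$ by a relatively compact polydisc, and choose $R>\sup|u_i|$. At a point of the Milnor set with $|F|\geq R$ we have $d\rho=\mathrm{Re}(a\,dF)$ on $Y_u$, where $a$ is continuous. The Milnor set is proper over the base. So there is a smooth non-decreasing function $r$, vanishing near $0$, with $r'(|F|)>1+|a|$ at all such points. Put
\[
\rho'=\rho+r(|F|)+|z|^2/2 .
\]
The first properness condition is clear.

A point of the new Milnor set is either a critical point or satisfies $d\rho'=\mathrm{Re}\left(a'(dF+z\,dz)\right)$ for some $a'$. In both cases it lies over the old Milnor set. If $z\neq0$, then $\bar z=a'z$. Hence $|a'|=1$, and so $|F|<R$ by the choice of $r$. If $z=0$, the two potentials coincide. Thus, on the new Milnor set, a bound on $F+z^2/2$ bounds both $F$ and $z$. $\blacksquare$

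\section{Potentials on affine surfaces}\label{Sec: Affine}

In this section $S$ is integral.

\subsection{Vanishing cycles.}

Let $T$ be the affine space of polynomials $x^m+y^m+(\text{terms of degree}<m)$, with $m\geq4$. Let $\mathcal D\subset T$ be the discriminant, and let $L$ be the first integral homology of the affine curve corresponding to a base point of $T-\mathcal D$. It is the Milnor lattice of $x^m+y^m$.

Let $\Lambda\subset L$ be the set of vanishing cycles. Each of them vanishes along a path in $T-\mathcal D$ ending at a curve with one node. There is a unique function $q\colon L\to\bZ/2$ with $q(v+w)=q(v)+q(w)+\langle v,w\rangle$ and $q(\Lambda)=1$. We use the following theorem of W.~Janssen \cite{Ja}, which applies because the lattice contains $E_6$:
\[
\Lambda=\{v\in L\ :\ q(v)=1,\ \langle v,L\rangle=\bZ\}.
\]

\subsubsection{Lemma.}\label{Lem: cycles}

{\it If $m$ is large, every integral skew-symmetric $n\times n$ matrix is the intersection matrix of $n$ linearly independent elements of $\Lambda$.}

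\smallskip

\proof For large $m$ the lattice $L$ contains $2n$ mutually orthogonal planes with bases $a_k,b_k$, where $\langle a_k,b_k\rangle=1$. Each plane contains a vector $v_k$ with $q(v_k)=1$. Given a matrix $(n_{ij})$, put
\[
\delta_j=a_j+\sum_{i<j}n_{ij}b_i+\epsilon_jv_{n+j},
\]
and choose $\epsilon_j\in\{0,1\}$ so that $q(\delta_j)=1$. Then $\langle\delta_j,b_j\rangle=1$, so $\delta_j\in\Lambda$. The $\delta_j$ are independent, and $\langle\delta_i,\delta_j\rangle=n_{ij}$ for $i<j$. $\blacksquare$

\medskip

By this lemma and the Picard-Lefschetz formula, we can choose independent $\delta_1,\dots,\delta_n\in\Lambda$ such that the monodromy attached to $\delta_i$ is
\begin{align}\label{Eq: PL}
\delta_j\mapsto\delta_j+c_{ij}\delta_i .
\end{align}

\subsection{The surface.}

Join a point of the cut plane to $u^0_1,\dots,u^0_n$ by arcs in the cut plane which are otherwise disjoint and are straight near their ends. Let $\Gamma$ be the union of these arcs and of small closed discs around the $u_i^0$.

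Map $\Gamma$ continuously to $T$ as follows. The $i$-th arc follows a path along which $\delta_i$ vanishes, ending at a point $\tau_i\in\mathcal D$. On the $i$-th disc the map is complex affine and meets $\mathcal D$ only at $\tau_i$, transversally. By Mergelyan's theorem this map is uniformly approximated by a polynomial map $\tau\colon\bC\to T$.

A small correction by Lagrange interpolation gives polynomial maps $\tau_u$, holomorphic in $u\in B$, with $\tau_u(u_i)=\tau_i$. Let $\Delta$ be a thin simply connected neighbourhood of $\Gamma$. By the argument principle, $\tau_u|_\Delta$ meets $\mathcal D$ only at the $u_i$, and does so transversally. Put
\[
U_u=\{(x,y,\lambda)\in\bC^3\ :\ \tau_u(\lambda)(x,y)=0\},\qquad Y_u=U_u\cap\{\lambda\in\Delta\},\qquad F=\lambda .
\]
Then $Y_u$ is smooth and (1) holds. The leading form $x^m+y^m$ is fixed and has distinct roots, so (2) holds with $\rho=|x|^2+|y|^2$.

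We may add a small generic multiple of $\prod(\lambda-u_i^0)$ to the constant term of $\tau$. By Bertini's theorem the whole affine surface $U_{u^0}$ is then smooth. The function $f=\lambda$ on it has finitely many critical points. The closure of $U_{u^0}$ in $\mathbb P^2\times\bC$ is smooth over $\bC$ along the boundary, and the boundary is \'etale over $\bC$. So there are no vanishing cycles at infinity, and $f$ is cohomologically tame.

\subsubsection{Lemma.}\label{Lem: affine}

{\it After shrinking $B$ and $\Delta$, there is a holomorphic relative $2$-form $\omega$ on $Y$ satisfying (3).}

\smallskip

\proof By \eqref{Eq: PL} the $\delta_j$ span a local system of rank $n$ on the complement of the divisors $\lambda=u_i$ in $B\times\Delta$. Let $\cP$ be the sheaf of holomorphic functionals $\Pi$ on this local system for which
\begin{align}\label{Eq: coordinates}
\Pi(\delta_i)\qquad\text{and}\qquad\Pi(\delta_j)-\frac{c_{ij}}{2\pi\ii}\,\Pi(\delta_i)\log(\lambda-u_i),\quad j\neq i,
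\end{align}
are holomorphic near $\lambda=u_i$. It is locally free of rank $n$ on $B\times\Delta$, with local coordinates \eqref{Eq: coordinates}. By Lemma \ref{Lem: periods}, the rule $\delta_j\mapsto\varphi_j$ defines a global section of $\cP$.

The periods of the fibrewise forms $x^ay^b\,dx/\partial_y\tau_u(\lambda)$ also define sections of $\cP$. Indeed, for them the functions \eqref{Eq: coordinates} are single-valued and grow at most logarithmically. We claim that these sections generate $\cP$. At a smooth fibre this is the algebraic de Rham theorem for an affine curve.

Let $C$ be a fibre over $\lambda=u_i$. Our forms span the sections of its dualizing sheaf. Suppose that a linear combination of the coordinates \eqref{Eq: coordinates}, with coefficients $z_1,\dots,z_n$, vanishes on all of them. Consider the forms with zero residue at the node, i.e. the regular forms on the normalization. On them the first coordinate vanishes, and the others are the integrals over the images of the $\delta_j$ in $H_1(C,\bZ)=L/\bZ\delta_i$. Since the normalization is affine, such forms represent all of $H^1(C,\bC)$. Hence $z_j=0$ for $j\neq i$. There is also a form with non-zero residue, so $z_i=0$. This proves the claim.

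After shrinking $B$ and $\Delta$, finitely many of our forms $\alpha_1,\dots,\alpha_l$ generate $\cP$. By Cartan's Theorem B there are holomorphic functions $g_k$ on $B\times\Delta$ such that $\sum g_k\alpha_k$ has period $\varphi_j$ on $\delta_j$. Take $\omega=2\pi\,d\lambda\wedge\sum g_k\alpha_k$. $\blacksquare$

\section{Gauss-Manin system and Frobenius manifold}

\subsection{Oscillating integrals.}

In a global model, let $\Gamma_i$ be the thimble swept out by $\delta_i$ over the $i$-th ray. The integral over $\Gamma_i$ is understood as the limit of the integrals over its compact parts $\{|F-u_i|\leq R\}$.

\subsubsection{Lemma.}\label{Lem: GM}

{\it Let $(Y,F,\omega)$ be a twisted LG model of $M$ of dimension $d$.

\smallskip

(i) The Kodaira-Spencer map identifies $(T_uM,\circ)$ with the Jacobi algebra of $F_u$. It sends $e$ to $1$, $E$ to the class of $F$, and $g$ to the residue pairing of $\omega$, computed in the frames of (3).

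\smallskip

(ii) If the model is global, then for $\mathrm{Re}\,\theta>0$
\[
\int_{\Gamma_i}e^{-F/\theta}\omega=(2\pi\theta)^{d/2}g(y_i,e).
\]

(iii) For a flat field $v$ put $J_i(v)=-\theta\,\partial_v\int_{\Gamma_i}e^{-F/\theta}\omega$. Then
\[
\theta^2\partial_\theta J_i(v)=J_i(A_0v)+\theta J_i(A_\infty v),\qquad\text{where}\quad A_0=\cU,\quad A_\infty=\tfrac d2-\cV .
\]
}

\proof (i) The Jacobi algebra is the algebra of functions on the $n$ critical points. The image of $v$ takes the value $v(u_i)$ at the $i$-th one. This gives the statements about $\circ$, $e$ and $E=\sum u_i\,\partial/\partial u_i$.

Write $\omega=a\,dz_1\wedge\dots\wedge dz_d$ near the $i$-th critical point. The residue pairing of the $i$-th idempotent with itself is $a^2/\det\mathrm{Hess}\,F_u$. By the leading term of (3) this equals $g(\nu_i,e)^2$, and we conclude by \eqref{Eq: norm}.

(ii) By \eqref{Eq: GL}, the period of $\omega/dF$ on $\delta_i$ is $(2\pi)^{d/2}$ times the Riemann-Liouville integral of $\varphi_i$ of order $d/2-1$. This holds near $u_i$, and hence along the whole ray by analytic continuation. The function $\varphi_i$ grows polynomially, because \eqref{Eq: Fuchs} is Fuchsian. The Riemann-Liouville integral multiplies its Laplace transform $\theta g(y_i,e)$ by $\theta^{d/2-1}$.

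(iii) The first equation in \eqref{Eq: flat} gives $J_i(v)=(2\pi\theta)^{d/2}g(y_i,v)$. Now apply the second one. $\blacksquare$

\medskip

Thus the derivatives of $\omega$ along the flat fields put the Gauss-Manin connection into Birkhoff normal form. For $M=QH(Q_3)$ and $d=3$, these are the formulas for $A_0$ and $A_\infty$ found in \cite{GoSm}.

\subsection{Proof of Theorem \ref{Thm}.}\label{SubSec: Proof}

Part (i) and the implication (a)$\Rightarrow$(b) follow from Lemmas \ref{Lem: surface} and \ref{Lem: stab}. The implication (b)$\Rightarrow$(c) is trivial, and (a)$\Rightarrow$(d) was proved in Section \ref{Sec: Affine}.

Assume (c) or (d). In the first case Lemma \ref{Lem: stab} allows us to make $d$ even, and in the second case $d=2$. Continue the cycles $\delta_j$ inside the part of $\Delta$ which lies in the cut plane. By \eqref{Eq: GL},
\[
\varphi_j=(2\pi)^{-d/2}\,\partial_\lambda^{\,d/2-1}\int_{\delta_j}\frac{\omega}{dF}.
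\]
By the Picard-Lefschetz formula, the monodromy around $u_i$ adds an integer multiple of $\delta_i$ to $\delta_j$. So it adds an integer multiple of $\varphi_i$ to $\varphi_j$. By \eqref{Eq: log} it adds $c_{ij}\varphi_i$. Since $\varphi_i\neq0$, we get $c_{ij}\in\bZ$, which is (a). $\blacksquare$

\subsection{Quantum cohomology.}

Let $X$ be a smooth projective variety of dimension $d\geq2$. Assume that its big quantum cohomology converges on some open set and is generically semisimple there. This holds for every Fano variety with generically semisimple small quantum cohomology \cite{Co}, and for every flag variety $G/P$ \cite{LLYZ}. Theorem \ref{Thm} and Lemma \ref{Lem: GM} give the following.

\subsubsection{Corollary.}\label{Cor}

{\it Near a general point, $QH(X)$ is the Frobenius manifold of a global Calabi-Yau twisted LG model of dimension $d$. The integrals over the thimbles of this model give a full system of solutions of the quantum differential equation. An untwisted global model exists if and only if the Stokes matrix of $X$ is integral. In particular, it exists if this matrix is the Euler matrix of an exceptional collection, as Dubrovin's conjecture predicts.}

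\medskip

If $X$ satisfies Gamma conjecture II of \cite{GGI}, the $y_i$ are the flat sections attached by the Gamma class to a full exceptional collection. Lemma \ref{Lem: GM} then identifies the lattice of thimbles with $K_0(X)$, and the oscillating integrals with the central charges, up to a common normalization.

\subsection{Algebraic models.}\label{SubSec: Limits}

Conditions (b) and (d) cannot be merged for all Frobenius manifolds. Take $n=2$ and $c_{12}=3$; such a manifold exists by \cite[Lecture 4]{Du1}. The monodromy of $(\varphi_1,\varphi_2)$ around $\lambda=\infty$ is a product of two transvections, and its trace is $2-c_{12}^2=-7$. So it is not quasi-unipotent. By the monodromy theorem, in a global LG model of this manifold $F_u$ cannot be a regular function on an algebraic variety. For quantum cohomology the monodromy at infinity is quasi-unipotent, so this argument does not apply to it.

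\appendix

\section{Proof of Lemma \ref{Lem: convex}}

\subsection{Convex integration.}

Let $H$ be a manifold. An open subset $\mathcal R\subset J^1(H,\bC)$ is called \textit{ample} if the following holds for every jet $(q,z,A)$ and every covector $l\in T_q^*H$: each connected component of
\[
\{v\in\bC : (q,z,A+l\otimes v)\in\mathcal R\}
\]
has convex hull $\bC$. We use Gromov's theorem (\cite[2.4.3]{Gr}, \cite[Ch.~18]{ElMi}) in the following form.

\smallskip

\textbf{Fact:} let $\mathcal R$ be open and ample. Suppose that a section of $\mathcal R$ is, near a closed subset of $H$, the $1$-jet of a function. Then there is a smooth function which agrees with the given one near this subset and whose $1$-jet lies in $\mathcal R$ everywhere.

\subsection{The tangential direction.}

Choose vertical vector fields $\xi,\xi'$ along $H$ such that $\xi$ is tangent to $H$, $\xi's=1$, and $(\xi',\xi)$ is a positive basis. Put $a=\alpha(\xi)$. The function $\alpha_1(\xi)$ has no zeros and equals $a$ on $H\cap Z$. Interpolating between the two in a small neighbourhood of $H\cap Z$, we get a function $a_1$ without zeros which equals $a$ near $H\cap Z$.

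Let $\mathcal R=\{(q,z,A): a(q)+A(\xi)\neq0\}$. Each of the sets in the definition of ampleness is empty, or $\bC$, or the complement of a point. So $\mathcal R$ is ample. Choose a $1$-form $l$ on $H$ with $l(\xi)=1$. The section $z=0$, $A=(a_1-a)\,l$ lies in $\mathcal R$, and near $H\cap Z$ it is the jet of the zero function.

We obtain a function $h_0$ on $H$, vanishing near $H\cap Z$, such that $a+\xi h_0$ has no zeros. Its support is closed in $W$ and disjoint from $Z$. Hence it extends to a function on $W$ which vanishes near $Z$. Put $\alpha'=\alpha+dh_0$.

\subsection{The normal direction.}

Since $\alpha'(\xi)\neq0$, positivity of $\alpha'$ at a point of $H$ means that $\alpha'(\xi')$ lies in a certain open half-plane. This already holds near $H\cap Z$. Half-planes are convex. So a partition of unity gives a function $k$ on $H$, vanishing near $H\cap Z$, such that $\alpha'(\xi')+k$ lies in the required half-plane everywhere.

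Extend $k$ to $W$ so that it vanishes near $Z$, and put $h=h_0+sk$. Along $H$ we have $\alpha+dh=\alpha'+k\,ds$, and this form is positive. $\blacksquare$

\end{document}
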